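\documentclass[12pt]{amsart}
\usep\
ackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}\newcommand{\CC}{\mathbb C}\newcommand{\HH}{\mathbb H}
\newcommand{\ZZ}{\mathbb Z}\newcommand{\QQ}{\mathbb Q}\newcommand{\FF}{\mathbb F}
\newcommand{\cR}{\mathcal R}\newcommand{\cC}{\mathcal C}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SO}{SO}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Or}{O}\DeclareMathOperator{\U}{U}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Exp}{Exp}
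\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\rad}{rad}\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\gr}{gr}\DeclareMathOperator{\wt}{wt}\DeclareMathOperator{\ev}{ev}

\title[Euler characteristics of real character varieties]{Higgs bundles and Euler characteristics of real character varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Euler characteristic of the moduli space of representations of a surface group in $\Sp(2n,\RR)$, for every $n$, every genus $g\geq2$ and every value of the Toledo invariant. The answer is an infinite product built from two theta series. The same series give the answer for $\Or(p,q)$, $\SO^*(2n)$, $\Sp(p,q)$, $\GL(n,\RR)$ and $\GL(n,\HH)$. The invariant computed is the ordinary Euler characteristic of the singular moduli space. The key step is a factorization theorem for the number of semistable self-dual Hodge bundles over a finite field, which accounts exactly for the singularities.
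\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed oriented surface of genus $g\geq2$ and let $G$ be a real reductive group. This paper concerns the topology of the character variety
\[
\cR(G)=\Hom^{\mathrm{red}}(\pi_1(X),G)/G .
\]
Our main example is $G=\Sp(2n,\RR)$. Here the Toledo invariant splits $\cR(G)$ into open and closed pieces $\cR_d$, with $|d|\leq n(g-1)$.

For $n=1$, Hitchin \cite{Hi} described the spaces $\cR_d$ with $d\neq0$ completely. He also introduced a programme for the general case: to recover the topology of $\cR(G)$ from the critical points of the $L^2$-norm of the Higgs field. Garc\'{\i}a-Prada, Gothen and Mundet i Riera \cite{GGM}, extending \cite{Go}, found the local minima for $\Sp(2n,\RR)$, and so counted the components of $\cR_0$ and $\cR_{n(g-1)}$. Two obstacles stand in the way of any invariant which involves \emph{all} the critical points. The spaces are singular, and the critical loci are moduli spaces of chains of bundles with quadratic forms, about which little is known. We overcome both obstacles for the Euler characteristic.

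Put $Q=4^{g-1}$. Let $\bar r\in\{0,1\}$ denote the parity of $r$, and define
\begin{align*}
\Theta_0(z,y)&=\sum_{r\in\ZZ}(Qz)^{r^2}y^{\bar r},\\
\Theta_1(z,y)&=\sum_{a\in\ZZ,\ b\geq0}(Qz^2)^{a^2+b^2+b}
\left(\frac{(1+\sqrt y)^{(a+b)(a+b+1)}(1-\sqrt y)^{(a-b)(a-b-1)}}{y^{b(b+1)}}\right)^{g-1}.
\end{align*}
Both lie in $1+z\QQ[y^{\pm1}][[z]]$. There are unique series $\Phi_0,\Phi_1$ of the same kind solving the triangular system
\begin{equation}\label{eq:Phi}
\Theta_\delta(z,y)=\prod_{m\text{ odd}}\Phi_\delta\bigl(z^m,y^{(-1)^{(m-1)/2}}\bigr)\prod_{m\text{ even}}\Phi_{1-\delta}(z^m,1),\qquad\delta=0,1,
\end{equation}
where $m\geq1$. Finally, set
\begin{equation}\label{eq:RH}
H_\delta(z,y)=\prod_{k\geq1}\Phi_\delta\bigl(z^{2^k},y^{2^k}\bigr)^{1/2^k},\qquad R_\delta=\Phi_\delta^2H_\delta .
\end{equation}
We prove the following in Section~\ref{sec:main}.

\begin{theorem}\label{thm:main}
The Euler characteristics of the spaces $\cR_d(\Sp(2n,\RR))$ are given by
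\[
\sum_{n\geq0}\sum_{d\in\ZZ}\chi\bigl(\cR_d(\Sp(2n,\RR))\bigr)z^{2n}y^d=R_1(z,y)\,R_1(z,y^{-1}).
\]
More generally, the Euler characteristic of each space below is the coefficient of the indicated monomial in the indicated series.
\[
\begin{array}{lll}
\cR_d(\Sp(2n,\RR))&z^{2n}y^d&R_1(z,y)R_1(z,y^{-1})\\
\cR_d(\SO^*(2n))&z^{2n}y^d&H_1(z,y)H_1(z,y^{-1})\\
\cR(\Or(p,q))&z^{p+q}y^{p-q}&R_0(z,y)R_0(z,y^{-1})\\
\cR(\Sp(p,q))&z^{2p+2q}y^{2p-2q}\quad&H_0(z,y)H_0(z,y^{-1})\\
\cR(\GL(n,\RR))&z^n&R_0(z,1)R_1(z,1)\\
\cR(\GL(n,\HH))&z^{2n}&H_0(z,1)H_1(z,1)\\
\cR(\Or(n,\CC))&z^n&R_0(z,1)H_1(z,1)\\
\cR(\Sp(2n,\CC))&z^{2n}&H_0(z,1)R_1(z,1)
\end{array}
\]
\end{theorem}

For the remaining classical families, $\U(p,q)$ and $\GL(n,\CC)$, the Euler characteristic is zero, because the Jacobian acts with finite stabilizers.

For the maximal representations studied in \cite{GGM} the formula becomes very simple.

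\begin{corollary}\label{cor:max}
Let $\Psi(z)=\sum_{i\geq0}(Qz)^{i(i+1)/2}$. Then
\[
\sum_{n\geq0}\chi\bigl(\cR_{n(g-1)}(\Sp(2n,\RR))\bigr)z^n=\Psi(z)^4\prod_{k\geq1}\Psi\bigl(z^{2^k}\bigr)^{2^{1-k}}.
\]
In particular, $\chi(\cR_{n(g-1)})$ is a polynomial of degree $n$ in $4^{g-1}$, and its leading coefficient is the sum of the divisors of $2n+1$.
\end{corollary}

The proof has three steps. Non-abelian Hodge theory first reduces the problem to the moduli spaces of \emph{simple} self-dual Hodge bundles. Next we compare these with the stack of all semistable self-dual Hodge bundles, by M\"obius inversion over a finite field. The obstruction groups $\Ext^2$ do not vanish. Their whole effect is one extra factor for each irreducible representation of $\mathrm{SL}_2$, much as in Arthur's parametrization of automorphic forms (Theorem~\ref{thm:factor}). This is the origin of \eqref{eq:Phi}. Lastly we vary the stability condition and apply Siegel's mass formula. This shows that the contribution of the stack is a square, whose root involves only Higgs fields with Jordan blocks of distinct sizes (Theorem~\ref{thm:square}). These are counted by a local calculation. For a very general curve, the outcome is the Euler characteristic of the space of simple self-dual Hodge bundles with any prescribed ranks and degrees (Theorem~\ref{thm:refined}).

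Let us place this among earlier results. For $\GL(n,\CC)$, the Betti numbers of the smooth twisted character varieties are known by \cite{Sc,Me}, and the Euler characteristic for $\mathrm{PGL}(n,\CC)$ was found in \cite{HRV}. The singular varieties were treated in ranks two and three in \cite{MM,BH}. For real groups of closed surfaces, the calculations beyond $\pi_0$ that we know in the literature concern small rank, for instance \cite{Hi,WW,AC}. Irreducibility of moduli spaces of chains without a form is proved in \cite{BGGH}.

Several of our tools are borrowed. Wall crossing for chains, and the idea of discarding all terms divisible by the Jacobian, come from \cite{GHS,GH}. Counting simple objects by M\"obius inversion is due to Reineke \cite{Re} for hereditary categories. Counts of nilpotent objects in the presence of $\Ext^2$ appear in \cite{BSV}, and Hall modules of self-dual objects in \cite{Yo}. The estimate in Lemma~\ref{lem:lefschetz}(3) is a case of the Arakelov--Milnor inequality of \cite{BCGT}. The product in Lemma~\ref{lem:local} is the kernel of Schur's $Q$-functions \cite[III.8]{Ma}.

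We do not determine individual Betti numbers, and we do not treat exceptional groups.

The paper is organized as follows. Section~\ref{sec:hodge} contains the reduction to simple Hodge bundles, and Section~\ref{sec:count} sets up the counting. The factorization theorem is proved in Section~\ref{sec:factor}. The semistable stack is evaluated in Sections~\ref{sec:lefschetz} and \ref{sec:dist}, and the results are assembled in Section~\ref{sec:main}.

\section{Hodge bundles and representations of surface groups}\label{sec:hodge}

\subsection{Hodge bundles and duality}

Give $X$ a complex structure, with canonical bundle $K$ and Jacobian $J$. The spaces $\cR(G)$ do not depend on it, so we assume that $X$ lies over the generic point of the moduli space of curves over $\QQ$.

A \textbf{Hodge bundle} is a graded vector bundle $E=\bigoplus_{p\in\QQ}E_p$ with maps $\varphi\colon E_p\to E_{p-1}\otimes K$. Its \textbf{class} $[E]$ is the list of ranks $r_p$ and degrees $d_p$ of the $E_p$. It has \textbf{parity} $\delta\in\{0,1\}$ if all its weights $p$ lie in $\delta/2+\ZZ$. The shift $E\la c\ra$ has $E\la c\ra_p=E_{p-c}$. The dual $DE$ has $(DE)_p=E_{-p}^*$ and Higgs field $-\varphi^t$. The groups $\Ext^i(E,F)$ are the hypercohomology of
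\[
\textstyle\bigoplus\mathcal Hom(E_p,F_p)\longrightarrow\bigoplus\mathcal Hom(E_p,F_{p-1})\otimes K .
\]
Their Euler characteristic $\chi(E,F)$ depends only on $[E]$ and $[F]$, and Serre duality reads
\begin{equation}\label{eq:serre}
\Ext^i(E,F)^*=\Ext^{2-i}(F\la1\ra,E).
\end{equation}

For $\epsilon=\pm1$, an \textbf{$\epsilon$-form} on $E$ is an $\epsilon$-symmetric morphism $b\colon E\to DE$. If it is an isomorphism, we call $(E,b)$ an \textbf{$\epsilon$-bundle}. An $\epsilon$-bundle of parity $\delta$ is \textbf{real} if $\epsilon=(-1)^\delta$, and \textbf{quaternionic} otherwise. The forms $b(u,\varphi^{2p}v)$ on $E_p$ are symmetric in the first case and skew in the second.

Let $\cC$ be the category of semistable Hodge bundles of degree zero. It is abelian and of finite length, and its objects of a given class form a bounded family.

We use formal series in symbols $x^\alpha$ indexed by classes, with $x^\alpha x^\beta=x^{\alpha+\beta}$. We put $\psi_k(x^\alpha)=x^{k\alpha}$ and $\Exp(f)=\exp\sum_{k\geq1}\psi_k(f)/k$. We also define a ring endomorphism $[m]$ by
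\[
[m]x^\alpha=\prod_{i=0}^{m-1}x^{\alpha\la i-(m-1)/2\ra}.
\]

The simple objects of $\cC$ of class $\alpha$ form a space $\Sigma_\alpha$. On it $J$ acts by tensor product with finite stabilizers, so $\chi(\Sigma_\alpha)=0$. A simple object isomorphic to its dual has a form which is unique up to scale, and hence has a sign. Let $\Sigma^\pm_\alpha$ be the two resulting loci, and let
\[
s^\pm=\sum_\alpha\chi(\Sigma_\alpha^\pm)x^\alpha .
\]
We write $s_\delta^\RR$ and $s_\delta^\HH$ for the real and quaternionic parts of parity $\delta$.

By \textbf{specialization} we mean the substitution $x^\alpha\mapsto z^{\rk\alpha}y^{\tau(\alpha)}$, where
\[
\tau=\sum_p(-1)^pr_p\ \text{ in parity }0,\qquad\tau=\sum_{p\in\frac12+2\ZZ}d_p\ \text{ in parity }1 .
\]

\subsection{Reduction to simple Hodge bundles}

\begin{proposition}\label{prop:reduce}
The table of Theorem~\ref{thm:main} holds if $R_\delta$ and $H_\delta$ are taken to be the specializations of
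\[
\Exp\bigl(s_\delta^\RR+\tfrac12\psi_2(s_\delta^\HH-s_\delta^\RR)\bigr)\quad\text{and}\quad\Exp\bigl(s_\delta^\HH+\tfrac12\psi_2(s_\delta^\RR-s_\delta^\HH)\bigr).
\]
\end{proposition}

\begin{proof}
The space $\cR(G)$ is homeomorphic to the moduli space of polystable $G$-Higgs bundles \cite{GGM2}. This is a complex variety on which $\CC^*$ acts by scaling $\varphi$. Its Euler characteristic is that of the fixed locus, and may be computed by constructible decompositions.

In the first four cases, a $G$-Higgs bundle is a $\ZZ/2$-graded bundle with an odd Higgs field and a non-degenerate form for which $\varphi$ is skew. The form is, respectively, odd and skew, odd and symmetric, even and symmetric, even and skew. A polystable object is a sum of stable $\ZZ/2$-graded Higgs bundles of degree zero, and is determined by their multiplicities. These are invariant under duality and are even on self-dual summands of the wrong sign. They are otherwise arbitrary.

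The object is fixed by $\CC^*$ if and only if its summands are. By \cite[Lemma~4.1]{Si}, a fixed stable summand is a simple Hodge bundle, unique once we require $\sum pr_p=0$, together with one of its two $\ZZ/2$-gradings.

Take $G=\Sp(2n,\RR)$. The self-dual summands are the self-dual simple Hodge bundles of parity $1$, with either grading, and the two gradings give $d=\pm\tau$. For one of the gradings, the real summands contribute $\Exp(s_1^\RR)$, by Macdonald's formula for symmetric products. The quaternionic ones contribute $\Exp(\psi_2s_1^\HH)$. On the remaining summands duality acts freely. Since $\chi(\Sigma_\alpha)=0$, the dual pairs contribute $\Exp(-\frac12\psi_2(s_1^\RR+s_1^\HH))$. This gives the first line of the table, and the next three follow in the same way.

In the last four cases there is no $\ZZ/2$-grading, and each parity occurs once. For the complex groups the sign $\epsilon$ is prescribed. For $\GL(n,\RR)$ and $\GL(n,\HH)$ the Higgs field is self-adjoint for a symmetric, respectively skew, form. Multiplying that form by $(-1)^{p-\delta/2}$ on $E_p$ produces a real, respectively quaternionic, bundle.
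\end{proof}

\section{Counting self-dual Hodge bundles}\label{sec:count}

\subsection{Euler characteristics and point counts}

Each coefficient of each identity below involves finitely many moduli spaces, all defined over a finitely generated subring of $\CC$. After localizing this ring, their Euler characteristics, and the Lefschetz numbers of $D$, are the same in all fibres. The generic curve in each characteristic is ordinary \cite{Ko}. By our choice of $X$, we may therefore pass to a fibre over a finite field $\FF_q$, of large characteristic, where $X$ is ordinary. We enlarge $\FF_q$ when needed. In particular, $-1$ is a square, and $X$ has a rational point and a theta characteristic.

Objects are counted with weight $1/|\Aut|$. We write formulas over $\FF_q$, but regard each count as a function of $m$, by performing it over $\FF_{q^m}$. A stack of finite type with affine stabilizers is stratified by quotients by general linear groups \cite{Kr}. By the trace formula, its count lies in the ring of functions $m\mapsto\sum c_\lambda\lambda^m$ (finite sums, with $\lambda\in\overline\QQ^*$ and $c_\lambda\in\QQ$), localized at the functions $q^{km}-1$.

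Fix a valuation on $\overline\QQ$ with $\operatorname{val}(q)=1$. There is a homomorphism $\nu$ from this ring to rational functions in fractional powers of a variable $v$, given by
\[
\nu(\lambda^m)=v^{\operatorname{val}(\lambda)} .
\]
We call $f$ \textbf{null} if $\nu(f)=0$. We call it \textbf{regular} if $\nu(f)$ has no pole at $v=1$, and then write $\ev(f)$ for the value there. The count of a variety $Y$ is regular, with value $\chi(Y)$. Since Frobenius has a unit eigenvalue on $H^1(X)$, \emph{the count of $J$ is null}.

\begin{lemma}\label{lem:null}
Let $J'$ be $J$ or a generalized Jacobian of $X$. Suppose that $J'$ acts on a stack $\mathcal Z$ of finite type, and that $[\mathcal Z/J']$ has affine stabilizers. Then the count of $\mathcal Z$ is null.
\end{lemma}

\begin{proof}
By Lang's theorem, $\#\mathcal Z=\#J'\cdot\#[\mathcal Z/J']$, and $\#J$ divides $\#J'$.
\end{proof}

The lemma applies to any bounded family of non-zero Hodge bundles which is stable under tensor product with $J$, as one sees by taking determinants.

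\subsection{Semisimple objects}

What follows applies to $\cC$, and equally to the categories $\cL$ and $\cL_B$ of Section~\ref{sec:lefschetz}. Let $\mu(T)$ be the M\"obius function of the lattice of subobjects of $T$. It vanishes unless $T$ is semisimple, it is multiplicative over isotypic components, and $\mu(S^m)=(-1)^m|\operatorname{End}S|^{m(m-1)/2}$ for simple $S$. For an $\epsilon$-bundle $E$, let $\operatorname{st}(E)=\sum\mu(T)$, the sum being over the isotropic subobjects $T\subset E$. Summing over the $\epsilon$-bundles of a given parity, define
\[
A=\sum_E\frac{x^{[E]}}{|\Aut(E,b)|},\quad P=\sum_E\frac{\operatorname{st}(E)\,x^{[E]}}{|\Aut(E,b)|},\quad P'=\sum_E\frac{\mu(E)\,x^{[E]}}{|\Aut(E,b)|}.
\]

\begin{proposition}\label{prop:P}
\textup{(1)} For $\alpha\neq0$, the sum $\sum_{[T]=\alpha}\mu(T)/|\Aut T|$ is null.

\textup{(2)} We have $PP'=1$. The coefficients of $P$ are regular, and
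\[
\ev(P)=\Exp\bigl(s^\epsilon-\tfrac34\psi_2s^\epsilon+\tfrac14\psi_2s^{-\epsilon}\bigr).
\]
\end{proposition}

\begin{proof}
We use Euler's series
\[
e(w,q)=\sum_{m\geq0}\frac{w^m}{(1-q)\cdots(1-q^m)}=\exp\sum_{k\geq1}\frac{w^k}{k(1-q^k)} .
\]
The generating series in (1) is the product of $e(x^{[S]},|\operatorname{End}S|)$ over all simple $S$. Its logarithm is $\sum_{k,\alpha}\#\Sigma_\alpha(\FF_{q^k})x^{k\alpha}/k(1-q^k)$, which is null by Lemma~\ref{lem:null}.

If $E$ is not semisimple, then $N=\soc E\cap(\soc E)^\perp$ is non-zero. For $T$ isotropic and semisimple, so is $T+N$. Hence the poset of non-zero such $T$ is contractible, and $\operatorname{st}(E)=0$. If $E$ is semisimple, then $\Aut(E,b)$ is a product of finite classical groups. By the Solomon--Tits theorem \cite{So}, $\operatorname{st}(E)$ is $(-1)^{\text{split rank}}$ times the order of a maximal unipotent subgroup.

Thus $P$ and $P'$ are products over the closed points $\{S,DS\}$ of $\bigsqcup\Sigma_\alpha/D$. Put $w=x^{[S]+[DS]}$. The standard order formulas give the following factors at a rational point; in the first row we have summed over both quadratic forms of each positive dimension.
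\[
\begin{array}{llll}
&\text{group}&\text{factor of }P&\text{factor of }P'\\
S\in\Sigma^\epsilon&\Or_m&(1+x^{[S]})e(w,q^2)&(1-x^{[S]})e(w,q^{-2})\\
S\in\Sigma^{-\epsilon}&\Sp_{2m}&e(w,q^2)&e(q^{-2}w,q^{-2})\\
S\neq DS\text{ rational}&\GL_m&e(w,q)&e(q^{-1}w,q^{-1})\\
S\neq DS\text{ conjugate}&\U_m&e(w,-q)&e(-q^{-1}w,-q^{-1})
\end{array}
\]
At a point of degree $f$, replace $x,q$ by $x^f,q^f$. In each row the two factors are inverse to each other, so $PP'=1$.

The product of the factors $1+x^{[S]}$ is regular, with value $\Exp(s^\epsilon-\psi_2s^\epsilon)$. Since $\frac1{1-q^2}=\frac12\bigl(\frac1{1-q}+\frac1{1+q}\bigr)$, the logarithm of the rest of $P$ is
\begin{equation}\label{eq:log}
\sum_{k,\alpha}\frac{x^{k(\alpha+D\alpha)}}{2k}\left(\frac{\#\Sigma_\alpha(\FF_{q^k})}{1-q^k}+\frac{\#\{S\in\Sigma_\alpha:\operatorname{Frob}^kS=DS\}}{1+q^k}\right).
\end{equation}
The first fraction is null. The second numerator is zero unless $\alpha=D\alpha$. In that case its value is the Lefschetz number of $D$, namely $\chi(\Sigma_\alpha^+)+\chi(\Sigma_\alpha^-)$. So this part of $P$ has value $\Exp(\frac14\psi_2(s^++s^-))$.
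\end{proof}

\subsection{Isotropic extensions}

Fix a Hodge bundle $T$ and an $\epsilon$-bundle $E'$. Consider the $\epsilon$-bundles $E$ equipped with an isotropic subbundle $T$ and an isomorphism $T^\perp/T\simeq E'$. Let $C$ be the skew-adjoint summand of the complex computing $\Ext^*(DT,T)$. By \eqref{eq:serre}, $\HH^2(C)^*$ is the space of $(-\epsilon)$-forms on $T\la\frac12\ra$.

The extension $T^\perp$ has a class $\xi\in\Ext^1(E',T)$. The obstruction to completing it to $E$ is $\frac12\xi\cup\xi^t\in\HH^2(C)$. When this vanishes, the completions form a torsor under $\HH^1(C)$, and have automorphism group $\HH^0(C)$. So the count of the bundles $E$ is
\begin{equation}\label{eq:ext}
\frac{|\HH^1(C)|}{|\HH^0(C)|}\cdot\frac{\#\{\xi:\xi\cup\xi^t=0\}}{|\Hom(E',T)|}.
\end{equation}
If $\Ext^2(E',T)=\Ext^2(DT,T)=0$, this is a power of $q$ depending only on $[T]$ and $[E']$.

\section{The contribution of the singularities}\label{sec:factor}

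In this section we work in $\cC$. We fix one of the two types, real or quaternionic, and index $A$ and $P$ by the parity, read modulo $2$.

\begin{theorem}\label{thm:factor}
The coefficients of $A_\delta$ are regular, and
\[
\ev(A_\delta)=\prod_{m\geq1}[m]\ev(P_{\delta+m-1}).
\]
\end{theorem}

For semisimple $T$, let $M_\alpha(T)$ count the $\epsilon$-bundles $E$ of class $\alpha$ together with a morphism $T\to E$. Let $I_\alpha(T)$ count those for which the morphism is injective with isotropic image. Then $M_\alpha(0)=I_\alpha(0)$ is the coefficient of $x^\alpha$ in $A_\delta$, and
\begin{equation}\label{eq:start}
P_\delta=\sum_{\alpha,T}\frac{\mu(T)}{|\Aut T|}I_\alpha(T)x^\alpha .
\end{equation}

\begin{lemma}\label{lem:rec}
Let $T$ be semisimple.

\textup{(1)} Summing over the $(-\epsilon)$-forms $\eta$ on $T\la\frac12\ra$, with radical $T_0\la\frac12\ra$, we have
\[
I_\alpha(T)=\sum_\eta q^{c}\,M_{\alpha-[T]-[DT]}(T_0\la1\ra).
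\]
The integer $c$ depends only on $\alpha$, $[T]$ and $[T_0]$.

\textup{(2)} Summing over the quotients $T'$ of $T$ and the $\epsilon$-forms $\kappa$ on $T'$, we have
\[
M_\alpha(T)=\sum_{T',\kappa}I_{\alpha-[T'/\rad\kappa]}(\rad\kappa).
\]
\end{lemma}

\begin{proof}
(1) Let $\mathbf e$ be a non-trivial additive character of $\FF_q$. By orthogonality of characters, \eqref{eq:ext} equals
\[
\frac{q^{-\chi(C)}}{|\Hom(E',T)|}\sum_\eta\sum_\xi\mathbf e\bigl(\la\eta,\xi\cup\xi^t\ra\bigr).
\]
Fix $\eta$ and split $T=T_0\oplus T_1$. The quadratic form in $\xi$ factors through $\Ext^1(E',T_1)$. By \eqref{eq:serre}, the summand $T_0$ contributes
\[
|\Ext^1(E',T_0)|/|\Hom(E',T_0)|=q^{-\chi(E',T_0)}|\Hom(T_0\la1\ra,E')| .
\]
For the summand $T_1$, note that $F=E'\otimes T_1\la\frac12\ra$ is symplectic. The quadratic form is the Serre duality form on
\[
\Ext^1(E',T_1)=\HH^1(F_{1/2}\to F_{-1/2}\otimes K).
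\]
The exact sequence $H^0(F_{-1/2}\otimes K)\to\HH^1\to H^1(F_{1/2})$ is self-dual, so the image of its first map is Lagrangian. The form is therefore split, and its Gauss sum is $|\HH^1|^{1/2}$. As $\HH^0$ and $\HH^2$ are dual, $T_1$ contributes $q^{-\chi(E',T_1)/2}$. Now sum over $E'$.

(2) Let $T'$ be the image of the morphism and $\kappa$ the induced form. A complement to $\rad\kappa$ in $T'$ is non-degenerate, so it splits off from $E$. What remains is an $\epsilon$-bundle with an isotropic embedding of $\rad\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:factor}]
Starting from \eqref{eq:start}, apply the two parts of Lemma~\ref{lem:rec} alternately until the argument becomes zero. This happens eventually, since the rank of $\alpha$ drops.

The successive choices amount to a flag in $T$, with forms on some of its subquotients. The subquotients are of two kinds. There are the kernels $N_1,N_2,\dots$ of the quotient maps in (2). There are also objects $U_2,U_3,\dots$, where $U_m\la\frac{m-1}2\ra$ carries a non-degenerate form of sign $(-1)^{m-1}\epsilon$. Here even $m$ comes from (1) and odd $m$ from (2). The shifted $U_m$ has the chosen type, parity $\delta+m-1$, and some class $\beta_m$. The total class removed from $\alpha$ on its account has monomial $[m]x^{\beta_m}$.

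If $T$ is semisimple, then $\mu(T)/|\Aut T|$ times the number of flags with subquotients $T_i$ equals $\prod\mu(T_i)/|\Aut T_i|$. Indeed, on an isotypic component this is the identity $\binom{\sum m_i}2=\sum\binom{m_i}2+\sum_{i<j}m_im_j$.

Fix the classes of all the subquotients. Then the power of $q$ is fixed, and the sum becomes a product of independent sums. If some $N_i$ is non-zero, the product is null by Proposition~\ref{prop:P}(1). The sum over $U_m$ and its form is the coefficient of $x^{\beta_m}$ in $P'_{\delta+m-1}$.

Hence, up to null terms, $P_\delta$ is obtained by expanding
\[
A_\delta\prod_{m\geq2}[m]P'_{\delta+m-1}
\]
and multiplying each term by a power of $q$. By induction on the rank, $A_\delta$ is regular. Apply $\ev$, which sends $q$ to $1$, and use $PP'=1$.
\end{proof}

\section{Lefschetz bundles}\label{sec:lefschetz}

\subsection{Variation of the stability condition}

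At the generic point of $X$, a Hodge bundle is a sum of Jordan blocks, each occupying an interval of weights. We call $E$ \textbf{Lefschetz} if all these intervals are centred at $0$. Equivalently, each map $\varphi^{2p}\colon E_p\to E_{-p}\otimes K^{2p}$ is generically invertible. The divisors $\Delta_p$ of the determinants of these maps are the \textbf{branch divisors}. They are additive in exact sequences, and are preserved by $D$ and by $J$.

For $h\geq0$, let $W_h=\ker(\varphi^{2h+1}|E_h)\otimes K^{-h}$ and $n_h=\rk W_h$. Away from the branch divisors, $E$ is the direct sum of the blocks generated by the $W_h$. If $E$ is real or quaternionic, then $W_h$ is orthogonal or symplectic there. We call $E$, or its class, \textbf{distinguished} if all $n_h\leq1$.

A morphism of Lefschetz bundles is given generically by linear maps between the $W_h$, so its kernel and image are Lefschetz. Hence slope stability, tested on Lefschetz subbundles, has the usual properties. Let $\cL$ be the abelian category of Lefschetz bundles of degree zero which are semistable in this sense.

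Put $\wt E=\sum pr_p$. For $t\geq0$, define $t$-semistability of Hodge bundles by the slope $\mu_t=(\deg+t\wt)/\rk$.

\begin{lemma}\label{lem:lefschetz}
\textup{(1)} If $E$ and $F$ are Lefschetz, then $\Ext^2(E,F)=0$.

\textup{(2)} Semistable Lefschetz bundles with given ranks, total degree and degrees of branch divisors form a bounded family.

\textup{(3)} Fix a self-dual class. For $t\gg0$, a Hodge bundle of this class is $t$-semistable if and only if it lies in $\cL$.
\end{lemma}

\begin{proof}
A non-zero morphism of Jordan blocks cannot lower the centre. With \eqref{eq:serre}, this gives (1).

The projections onto the blocks generated by the $W_h$ have poles bounded in terms of the $\Delta_p$. So the sum of these blocks has bounded colength in $E$. A subbundle of $W_h$ generates a Lefschetz subsheaf of the same slope. Semistability therefore bounds the slopes of such subbundles, which gives (2).

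For (3), filter $E$ by the saturated sums of the blocks with centre at least $c$. Each $\gr_c\la-c\ra$ is Lefschetz. Any Lefschetz bundle satisfies $\sum pd_p\leq(2g-2)\sum p^2r_p$, because $\deg\Delta_p\geq0$. Hence $\sum_cc\deg\gr_c$ is bounded below in terms of $[E]$. If $E$ is $t$-semistable, then
\[
\sum_cc\deg\gr_c+t\sum_cc^2\rk\gr_c\leq0 .
\]
For large $t$ this forces $E$ to be Lefschetz, and then $E\in\cL$. Conversely, a subobject of a Lefschetz bundle has $\wt\leq0$, with equality only if it is Lefschetz. By (2), the degrees of subobjects are bounded above, uniformly for $E\in\cL$ of the given class. So $E$ is $t$-semistable for large $t$.
\end{proof}

\begin{proposition}\label{prop:wall}
The series $A_\cC-A_\cL$ and $A_\cL-P_\cL$ are null.
\end{proposition}

\begin{proof}
For a fixed class, there are finitely many walls in any bounded interval of $t$, and finitely many Harder--Narasimhan types at each; see \cite{GHS}. Let $t_0\geq0$, and let $t>0$ be close to $t_0$. Consider an $\epsilon$-bundle which is $t_0$-semistable but not $t$-semistable. Its maximal destabilizing subobject $T$ is isotropic, and all $t$-slopes of $E'=T^\perp/T$ and of $DT$ are smaller than $\mu_t(T)$. Since $\mu_t(T\la1\ra)=\mu_t(T)+t$, both $\Ext^2(E',T)$ and $\Ext^2(DT,T)$ vanish.

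By \eqref{eq:ext}, the count of such bundles with given $[T]$ is a multiple of the count of the possible $T$. This is null by Lemma~\ref{lem:null}. The first assertion now follows from Lemma~\ref{lem:lefschetz}(3).

The second follows from \eqref{eq:start} for $\cL$, together with \eqref{eq:ext}, Lemma~\ref{lem:lefschetz}(1) and Proposition~\ref{prop:P}(1).
\end{proof}

\subsection{A vanishing result}

Fix a finite non-empty set $B\subset X$ and a point $x_0\notin B$, all rational. Let $\cL_B\subset\cL$ consist of the objects whose branch divisors are supported in $B$. In $\cL_B$ we include the branch divisors in the class of an object. An \textbf{orientation} of a real object is a choice of a unit vector in $\det W_h$ at $x_0$, for each $h$ with $n_h>0$. For a quaternionic object we choose nothing.

\begin{proposition}\label{prop:vanish}
Let $\alpha$ be a class in $\cL_B$ which is not distinguished. Then the count of oriented $\epsilon$-bundles in $\cL_B$ of class $\alpha$ is regular, with value $0$.
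\end{proposition}

\begin{proof}
In the real case, the discriminants of the $W_h$ define double covers of $X\setminus B$, pointed over $x_0$. There are finitely many possibilities. We may assume that all are defined over $\FF_q$, and we fix one. Let $\cN$ be the stack of all oriented Lefschetz $\epsilon$-bundles with these data, and let $\cN^{ss}$ be its semistable part. The generic fibre of an object has automorphism group $\mathbf H=\prod\SO(W_h)$ or $\prod\Sp(W_h)$. Its absolute rank $\rho$ is positive, by hypothesis.

\smallskip\noindent\textbf{1.} Suppose that some orthogonal $W_h$ has rank $2$ and trivial cover. Then $\mathbb G_m$ acts on each object over $X\setminus B$, and for large $k$ its sections congruent to $1$ modulo $kB$ act over $X$. So the generalized Jacobian with modulus $kB$ acts on $\cN$ by twisting. Every isotropic Lefschetz subbundle is generically $\mathbb G_m$-invariant, so twisting preserves semistability. Twisting multiplies the determinant of the subobject generated by an isotropic line of $W_h$ by a non-zero power of the twisting line bundle. Thus Lemma~\ref{lem:null} applies, and $\#\cN^{ss}$ is null. We exclude this case from now on.

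\smallskip\noindent\textbf{2.} We count $\cN$ by Siegel's mass formula \cite{We}. The Tamagawa number of $\mathbf H$ is a fixed power of $2$. Outside $B$ the local stabilizers are hyperspecial. By Hasse--Minkowski, the global forms $W_h$ correspond to the local forms along $B$ whose Hasse invariants have product $1$. Detecting this condition by characters, we write $\#\cN$ as a fixed finite $\QQ$-linear combination of terms
\begin{equation}\label{eq:siegel}
q^c\prod_{i=1}^\rho L^B(k_i,\chi_i)\prod_{x\in B}m_x .
\end{equation}
Here the $k_i$ are the degrees of the basic invariants of $\mathbf H$. Each $\chi_i$ is trivial or is the character of one of the covers, and $L^B$ is the $L$-function of $X\setminus B$. By Step 1, $(k_i,\chi_i)\neq(1,1)$. The factor $m_x$ is the local density at $x$, weighted by a product of Hasse invariants.

We have
\[
L^B(k,\chi)=\frac{\det(1-q^{-k}\operatorname{Frob}\mid H^1_c(X\setminus B,\chi))}{\det(1-q^{-k}\operatorname{Frob}\mid H^2_c(X\setminus B,\chi))}.
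\]
Under $\nu$, every linear factor vanishes at $v=1$, and the denominator is $1$ or $1-v^{1-k}$ with $k>1$. So $\nu(L^B)$ vanishes to order at least $2g-2+|B|$.

To bound the pole of $m_x$, let $\mathbf L$ be the identity component of the group of graded isometries of a fibre. Let $\mathbf V$ be the space of Higgs fields on that fibre. Up to a power of $q$ and a constant, $|\mathbf L(\FF_q)|\,m_x$ is the weighted number of $\varphi\in\mathbf V(\cO_x/\mathfrak m_x^k)$, for a fixed $k\gg0$, which have the prescribed branch orders and are equipped with identifications of their discriminant covers with the given ones.

The identifications and the Hasse invariants are described by equivariant double covers of strata of this jet space. Hence the number is an integral combination of counts of varieties on which a split maximal torus of $\mathbf L$ acts. A subtorus fixing a jet fixes its polynomial lift, which is Lefschetz, so it has dimension at most $\rho$. Stratifying by stabilizers, we see that these counts are divisible by $(q-1)^{\rk\mathbf L-\rho}$. Thus $\nu(m_x)$ has a pole of order at most $\rho$.

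Altogether, the image of \eqref{eq:siegel} vanishes at $v=1$ to order at least $\rho(2g-2)>0$.

\smallskip\noindent\textbf{3.} It remains to see that $\#\cN-\#\cN^{ss}$ is null. Consider a Harder--Narasimhan stratum, with isotropic graded pieces $T_1,\dots,T_j$ and middle piece $E'$. By Lemma~\ref{lem:lefschetz}(1) and \eqref{eq:ext}, its count is a power of $q$ times the counts of the possible $T_i$ and $E'$. The count of the possible $T_1$ is null.

By Lemma~\ref{lem:lefschetz}(2), there are finitely many types of strata up to tensoring the $T_i$ by line bundles. The exponent of $q$ is an affine function of the degrees of these line bundles, which range over the lattice points of a rational polyhedron. The sums converge, since $\#\cN$ is finite. So the total is a finite sum of null functions, each multiplied by a rational function of $q$ whose denominator is a product of factors $1-q^k$.
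\end{proof}

\subsection{The square root}

Let $\boldsymbol\Theta_\delta=\sum_\alpha\chi^{\mathrm{orb}}(\cN_\alpha)x^\alpha$, where $\cN_\alpha$ is the stack of real distinguished Lefschetz bundles of parity $\delta$ and class $\alpha$. Here $\chi^{\mathrm{orb}}$ is the integral of $1/|\Aut|$ with respect to the Euler characteristic. Such a bundle has no non-zero isotropic Lefschetz subbundle. So it lies in $\cL$, and it is an orthogonal sum of simple objects of different classes.

\begin{theorem}\label{thm:square}
In $\cC$ we have $\ev(A_\delta)=\boldsymbol\Theta_\delta^2$ for the real type, and $\ev(A_\delta)=1$ for the quaternionic type.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:wall}, we must compute $\ev(P_\cL)$. It suffices to prove the same formulas in each $\cL_B$. Indeed, by Proposition~\ref{prop:P}, they then become identities of constructible functions on the monoid of branch divisors. Integration with respect to the Euler characteristic turns convolution into product, and commutes with the $\psi_k$.

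In $\cL_B$, the series $A-P$ is null as before. In the quaternionic case no non-zero class is distinguished, so Proposition~\ref{prop:vanish} gives the result.

In the real case put $Z=\ev(P)^{1/2}$. On distinguished classes the terms involving $\psi_k$ with $k\geq2$ do not contribute. So there $Z$ agrees with $\exp(s^\epsilon/2)$, which is $\boldsymbol\Theta_\delta$. We must show that $Z$ vanishes on all other classes.

For a set $I$ of weights, let $A_I$ and $P_I$ be the counts weighted by the quadratic character of the discriminant of $\bigoplus_{h\in I}W_h$ at $x_0$. Isotropic extension does not change this sign, so $A_I-P_I$ is null. Let $n_I=\sum_{h\in I}n_h$, and let $\iota_I$ multiply $x^\alpha$ by $(-1)^{n_I(\alpha)}$. We claim that
\begin{equation}\label{eq:twist}
\ev(P_I)=Z\cdot\iota_I(Z).
\end{equation}

Go through the table in the proof of Proposition~\ref{prop:P}. If $n_I(S)$ is even, the only change is that $1+x^{[S]}$ is twisted by a local system of order two on $\Sigma^\epsilon$. This does not affect $\ev$.

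If $n_I(S)$ is odd, the second row does not occur and the third is unchanged. In the first row the forms of odd dimension cancel, and the factor becomes $e(qw,q^2)$. In the fourth row it becomes $e(-w,-q)$. Thus the factor $1+x^{[S]}$ disappears, and the second fraction in \eqref{eq:log} changes sign. A point of $\Sigma^\epsilon$ therefore contributes $(1-w)^{1/4}$ to $\ev(P_I)$, whereas it contributes $(1+x^{[S]})^{1/2}(1-w)^{-1/8}$ to $Z$. Since $w=x^{2[S]}$, this proves \eqref{eq:twist}.

Suppose now that $\alpha$ is a non-distinguished class of least rank with $Z_\alpha\neq0$. Average \eqref{eq:twist} over all $I\subset\{h:n_h(\alpha)>0\}$ and take the coefficient of $x^\alpha$. On the left we get a multiple of the value in Proposition~\ref{prop:vanish}, which is $0$. On the right we get $\sum Z_{\alpha-\beta}Z_\beta$, summed over the $\beta$ with all $n_h$ even. By minimality this is $Z_\alpha$ or $2Z_\alpha$, a contradiction.
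\end{proof}

\section{Distinguished Lefschetz bundles}\label{sec:dist}

\subsection{The local calculation}

We return to the complex numbers. Let $\cO=\CC[[t]]$. For $a\in\ZZ^r$, consider the quadratic space over $\CC((t))$ with orthogonal basis $e_i$ and $(e_i,e_i)=t^{a_i}$, filtered by the spans of $e_1,\dots,e_i$. Let $c(a)$ be the Euler characteristic of the variety of lattices on which the form is integral and whose graded pieces are the $\cO e_i$.

\begin{lemma}\label{lem:local}
Put $u_i=(-1)^{r-i+1}x_i$, and expand in powers of $u_i$ and of $u_i/u_j$ for $i<j$. Then
\[
\sum_{a\in\ZZ^r}c(a)x_1^{a_1}\cdots x_r^{a_r}=\prod_i\frac1{1+u_i}\prod_{i<j}\frac{1-u_i/u_j}{1+u_i/u_j}.
\]
\end{lemma}

\begin{proof}
Define the \emph{type} of an integral lattice $L'$ to be the set $\Lambda$ of those $\lambda\geq0$ for which $t^\lambda$ is an elementary divisor of odd multiplicity. Then $L'$ is the orthogonal sum of scaled hyperbolic planes and of lines $\cO f_\lambda$, $\lambda\in\Lambda$, with $(f_\lambda,f_\lambda)=t^\lambda$.

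\smallskip\noindent\textbf{1.} Adjoin a vector $e$ with $(e,e)=t^a$. The extensions of $L'$ are the lattices $L=L'+\cO(e+w)$, where $w\in L'^\vee/L'$ and $t^a+(w,w)\in\cO$. We compute the Euler characteristic of those of each type by passing to fixed points.

The torus of the hyperbolic planes lets us assume that $w$ lies in the span of the $f_\lambda$. Next, let $\CC^*$ act with weights $2,\lambda,a$ on $t,f_\lambda,e$. The fixed points are
\[
w=\sum_{j=1}^kc_jt^{(a-\lambda_j)/2}f_{\lambda_j},\qquad c_j\in\CC,
\]
where $\lambda_1>\dots>\lambda_k$ are the elements of $\Lambda$ with $\lambda>a$, $\lambda\geq-a$ and $\lambda\equiv a\bmod2$. Put $\sigma_j=1+c_1^2+\dots+c_j^2$. Integrality means that $a\geq0$ or $\sigma_k=0$.

The Gram matrix of $e+w,f_{\lambda_k},\dots,f_{\lambda_1}$ is a constant matrix, scaled on both sides by increasing powers of $t^{1/2}$. By a triangular congruence we can bring the constant matrix to a symmetric permutation matrix, without changing $L$. Its transpositions give hyperbolic planes. Its fixed indices are those where the rank of the leading square submatrix increases by exactly one. The submatrix omitting $f_{\lambda_j},\dots,f_{\lambda_1}$ has corank $1$ if $\sigma_j=0$, and corank $0$ otherwise. Hence $\lambda_j$ leaves the type precisely when just one of $\sigma_{j-1},\sigma_j$ vanishes. Likewise, the multiplicity of $a$ changes parity precisely when $\sigma_k\neq0$.

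If $\sigma_{j-1}\neq0$, the sets of $c_j$ giving $\sigma_j\neq0$ and $\sigma_j=0$ have Euler characteristics $-1$ and $2$. If $\sigma_{j-1}=0$, they have Euler characteristics $0$ and $1$.

\smallskip\noindent\textbf{2.} On the free abelian group on types, let $\gamma_\lambda$ add or remove $\lambda$, with sign $(-1)^{\#\{\lambda'\in\Lambda\,:\,\lambda'>\lambda,\ \lambda'\equiv\lambda\}}$. Let $\partial_\lambda$ equal $\gamma_\lambda$ on types containing $\lambda$, and $0$ on the others. By Step 1, adjoining $e$ acts as
\[
\Gamma_a=\mathbf 1_{a\geq0}\,\gamma_a+2\sum_{\lambda>a,\ \lambda\geq-a,\ \lambda\equiv a}\partial_\lambda .
\]
So $c(a_1,\dots,a_r)$ is the sum of the coefficients of $\Gamma_{a_r}\cdots\Gamma_{a_1}(\emptyset)$.

Operators with indices of different parity commute. For equal parity we have the anticommutators $\{\gamma_\lambda,\gamma_{\lambda'}\}=2\delta_{\lambda\lambda'}$, $\{\gamma_\lambda,\partial_{\lambda'}\}=\delta_{\lambda\lambda'}$ and $\{\partial_\lambda,\partial_{\lambda'}\}=0$. It follows that:
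\begin{enumerate}
\item[(i)] $c(a)=0$ if $a_1<0$;
\item[(ii)] $c(a_1,\dots,a_r)=c(a_1,\dots,a_{r-1})$ if $a_r\geq0$;
\item[(iii)] $c(\dots,a,b,\dots)+(-1)^{a+b}c(\dots,b,a,\dots)$ is twice the value with $a,b$ omitted if $a+b$ is even and non-negative, and is zero otherwise.
\end{enumerate}
These rules determine $c$, since a negative entry can be moved to the front.

\smallskip\noindent\textbf{3.} The coefficients of the product obey the same rules. Rule (i) is clear. For (ii), extracting a non-negative power of $x_r$ amounts to setting $u_r=-1$ in the factors involving $u_i/u_r$. This leaves the product for $r-1$, with $u_i$ replaced by $-u_i$.

For (iii), the expansions of $\frac{1-\zeta}{1+\zeta}$ in $\zeta$ and of $\frac{1-\zeta^{-1}}{1+\zeta^{-1}}$ in $\zeta^{-1}$ add up to $2\sum_{k\in\ZZ}(-\zeta)^k$. After multiplying by this series with $\zeta=u_i/u_{i+1}$, we may set $u_{i+1}=-u_i$. The factors linking these two variables to the others then cancel, and $1/(1-u_i^2)$ remains. Converting from $u$ to $x$ gives (iii).
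\end{proof}

\subsection{The global formula}

Let $\Lambda$ be a finite subset of $\delta/2+\ZZ_{\geq0}$. Let $\alpha_\Lambda$ be the class with one block of top weight $h$ for each $h\in\Lambda$, and with $d_p=(2g-2)pr_p$. For $p>0$, let $y_p$ be the monomial which raises $d_p$ by one and lowers $d_{-p}$ by one. Put $\xi_h=\prod_{0<p\leq h}y_p^{-1/2}$. For $\eta\in\{\pm1\}^\Lambda$ define
\[
F_{\Lambda,\eta}=\prod_{h\in\Lambda}\Biggl(2(1+\eta_h\xi_h)^\delta\prod_{\substack{h'<h\\h'\in\Lambda}}\Bigl(1+\frac{\eta_h\xi_h}{\eta_{h'}\xi_{h'}}\Bigr)^2\prod_{\substack{h'<h\\h'\notin\Lambda}}\Bigl(1-\frac{\xi_h^2}{\xi_{h'}^2}\Bigr)\Biggr),
\]
where $p$ and $h'$ run over $\delta/2+\ZZ_{\geq0}$.

\begin{proposition}\label{prop:theta}
We have $\boldsymbol\Theta_\delta=\sum_{\Lambda,\eta}x^{\alpha_\Lambda}F_{\Lambda,\eta}^{2g-2}$. The specialization of $\boldsymbol\Theta_\delta$ is $\Theta_\delta(z,y)$.
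\end{proposition}

\begin{proof}
Let $\Lambda=\{h_1>\dots>h_r\}$. The bundles $E_p\otimes K^{-p}$, for $p\geq\delta/2$, form a chain of subsheaves of the last one, $L$. The bundle $L$ has an integral quadratic form, which is unimodular if $\delta=0$. The chain defines a complete flag in the generic fibre, with non-degenerate steps. These data determine $E$.

The $i$-th graded piece of $L$ is a line bundle with a rational quadratic form, whose divisor we call $a_i$. Given $a_i$, there are $2^{2g}$ such line bundles if $\deg a_i$ is even, and none otherwise. Each has two automorphisms. All remaining choices are local. Those for $L$ are counted by Lemma~\ref{lem:local}, with $x_i=\xi_{h_i}$. If $\delta=0$ we keep only the terms with $\sum a_i=0$, which removes the factors $1/(1+u_i)$.

Given $L$, the chains with prescribed colengths on all graded pieces form an iterated affine space bundle. A unit of colength in the $i$-th piece, between weights $h'+1$ and $h'$, lowers $d_{h'+1},\dots,d_{h_i}$ by one. So the chains contribute $\prod_i\prod_{h'<h_i}(1-\xi_{h_i}^2/\xi_{h'}^2)^{-1}$ to the local series.

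Integrating over configurations of points raises the local series to the power $\chi(X)=2-2g$. We then multiply by $2^{r(2g-1)}$, and select even degrees by averaging over the signs $\eta$. This gives the first assertion.

We now specialize. If $\delta=0$, all $\xi_h$ become $1$. Then $F_{\Lambda,\eta}$ vanishes unless $\Lambda=\{0,\dots,r-1\}$ and $\eta$ is constant, in which case it equals $2^{r^2}$. The class $\alpha_\Lambda$ has rank $r^2$ and $\tau=\bar r$. This gives $\Theta_0$.

If $\delta=1$, write $\lambda=h+\frac12$. Then $\xi_h$ becomes $y^{-1/2}$ for odd $\lambda$, and $1$ for even $\lambda$. So $F_{\Lambda,\eta}$ vanishes unless the $\lambda$ form a set $\{1,3,\dots,2a-1\}\cup\{2,4,\dots,2b\}$, and $\eta$ is $1$ on the even elements and constant on the odd ones. The rank is then $2n$ with $n=a^2+b^2+b$, and $\tau(\alpha_\Lambda)=(g-1)(a^2-b^2-b)$.

Let $\theta=\pm y^{-1/2}$ be the value of $\eta_h\xi_h$ on the odd elements. There are $\binom a2+\binom{b+1}2$ pairs $(h,h')$ of opposite parity in the product. For $ab$ of them $h'\in\Lambda$, and for the other $\binom{a-b}2$ we have $h'\notin\Lambda$. Hence
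\[
F_{\Lambda,\eta}=\pm2^n\theta^{-b(b+1)}(1+\theta)^{a+2ab}(1-\theta^2)^{\binom{a-b}2}.
\]
Since $a+2ab+\binom{a-b}2=\binom{a+b+1}2$, the two signs of $\theta$ give the terms $(\pm a,b)$ of $\Theta_1$. For $a=0$ there is a single term.
\end{proof}

\section{Euler characteristics: main results}\label{sec:main}

\subsection{Simple Hodge bundles}

\begin{theorem}\label{thm:refined}
Let $\boldsymbol\Theta_\delta$ be as in Proposition~\ref{prop:theta}. Define series $\boldsymbol\Phi_\delta$ and $\ell_\delta$ by
\[
\boldsymbol\Theta_\delta=\prod_{m\geq1}[m]\boldsymbol\Phi_{\delta+m-1},\qquad\boldsymbol\Phi_\delta=\Exp(\ell_\delta).
\]
Then the Euler characteristics of the spaces of simple real and quaternionic Hodge bundles on $X$ are given by
\[
s_\delta^\RR=\sum_{k\geq0}(2^{-k}+1)\psi_{2^k}\ell_\delta,\qquad s_\delta^\HH=\sum_{k\geq0}(2^{-k}-1)\psi_{2^k}\ell_\delta .
\]
\end{theorem}

\begin{proof}
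By Theorems~\ref{thm:factor} and \ref{thm:square} and induction on the rank, $\ev(P_\delta)$ is $\boldsymbol\Phi_\delta^2$ for the real type and $1$ for the quaternionic type. Proposition~\ref{prop:P} turns this into
\[
s^\RR-\tfrac34\psi_2s^\RR+\tfrac14\psi_2s^\HH=2\ell,\qquad s^\HH-\tfrac34\psi_2s^\HH+\tfrac14\psi_2s^\RR=0 .
\]
Adding and subtracting gives $(1-\frac12\psi_2)(s^\RR+s^\HH)=2\ell=(1-\psi_2)(s^\RR-s^\HH)$.
\end{proof}

\subsection{Representations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:refined}, the two series of Proposition~\ref{prop:reduce} are
\[
\Exp\Bigl(2\ell_\delta+\sum_{k\geq1}2^{-k}\psi_{2^k}\ell_\delta\Bigr)\quad\text{and}\quad\Exp\Bigl(\sum_{k\geq1}2^{-k}\psi_{2^k}\ell_\delta\Bigr).
\]
On classes of total degree zero, a shift by $1$ reverses the sign of $\tau$. So $[m]$ multiplies $\tau$ by $(-1)^{(m-1)/2}$ for odd $m$, and produces classes with $\tau=0$ for even $m$. It always multiplies the rank by $m$. By Proposition~\ref{prop:theta}, the specializations of the $\boldsymbol\Phi_\delta$ therefore solve \eqref{eq:Phi}. Hence the two series specialize to \eqref{eq:RH}.
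\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:max}]
Replace $z^2$ by $zy^{1-g}$ and let $y\to\infty$. In \eqref{eq:Phi} for $\delta=1$, all factors with $m\geq2$ tend to $1$. In $\Theta_1(z,y)$ only the terms with $b=0$ survive, and in $\Theta_1(z,y^{-1})$ only those with $a=0$. So $\Phi_1(z,y)\Phi_1(z,y^{-1})$ tends to
\[
\sum_{a\in\ZZ}(Qz)^{a^2}\sum_{b\geq0}(Qz)^{b^2+b}=\Psi(z)^2,
\]
by an identity of Gauss. Now apply \eqref{eq:RH}. The terms of top degree in $Q$ come from $\Psi(z)^4$. By Legendre's theorem, the number of ways of writing $n$ as an ordered sum of four triangular numbers is the sum of the divisors of $2n+1$.
\end{proof}

\begin{remark}
For $g=2$, Theorem~\ref{thm:main} gives the following values of $\chi(\cR_d(\Sp(2n,\RR)))$.
\[
\begin{array}{c|rrrr}
|d|&0&1&2&3\\\hline
n=1&0&16&&\\
n=2&288&-192&100&\\
n=3&2048&7216&-2048&576
\end{array}
\]
Some cases can be checked independently. For $n=1$ and $d\neq0$ the theorem gives $2^{2g}\binom{2g-2}{2|d|}$, as follows from \cite{Hi}. For $\Sp(2,\CC)$ it gives $2^{4g-3}-3\cdot2^{2g-2}$, in agreement with \cite{MM}.

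For maximal representations in $\Sp(4,\RR)$ and $\Sp(6,\RR)$ it gives $6Q^2+Q$ and $8Q^3+4Q^2$. The same numbers result from listing the fixed points through the Cayley correspondence of \cite{GGM}. In rank two, orthogonal bundles contribute $4Q^2+Q$ and chains of length two contribute $2Q^2$. In rank three, orthogonal bundles contribute $4Q^2$, sums of a line bundle and a chain of length two contribute $8Q^3$, and chains of length three contribute $0$.
\end{remark}

\end{document}
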